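\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{problem}[thm]{Problem}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}

\begin{document}
\title{Deformation of singular pseudoholomorphic curves in four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study simple pseudoholomorphic curves with arbitrary singularities in an almost complex four-manifold $(X,J)$, where $J$ need not be generic or integrable.
We prove that such a curve survives every small perturbation of $J$ as soon as its Chern number is positive, even if the linearized equation is obstructed.
With $J$ and the genus fixed, it is a limit of immersed curves if the Chern number is at least two, and of nodal curves if it is at least four.
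For rational curves, we determine how many curves it splits into.
The answer is the multiplicity known from algebraic geometry.
\end{abstract}
\maketitle

\section{Introduction}
Ever since Gromov's work \cite{G}, pseudoholomorphic curves in four-manifolds have been compared with curves on algebraic surfaces.
For a single curve the comparison is very precise: by the theorem of Micallef and White \cite{MW}, its singularities are those of a complex curve up to a $C^1$ change of coordinates.
It is also precise for deformations of immersed curves.
Let $u\colon\Sigma\to X$ be a closed $J$-holomorphic curve, and put $c(u)=\deg u^*TX$.
If $u$ is an immersion and $c(u)\geq1$, the linearized equation is unobstructed for every $J$.
This is the automatic transversality theorem of Gromov and Hofer--Lizan--Sikorav \cite{G,HLS}.

Much less is known when $u$ has branch points, that is, zeros of $du$.
Two basic questions are the following.
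\begin{problem}\label{pr:1}
Let $u$ be a simple $J$-holomorphic curve with $c(u)\geq1$.
Does every almost complex structure close to $J$ admit a holomorphic curve close to $u$?
\end{problem}
\begin{problem}\label{pr:2}
If $c(u)$ is not too small, can $u$ be approximated by immersed, or even nodal, curves of the same genus, without changing $J$?
\end{problem}

For algebraic surfaces, Problem \ref{pr:2} is classical.
It was answered by Zariski, Arbarello--Cornalba and Harris \cite{Z,AC,Ha}, and the answer is the first step in the theory of Severi varieties; see \cite{DS}.
The proofs use the dimension theory of analytic spaces.
This is not available for a smooth $J$, since the moduli space is then only the zero set of a smooth map.

The known results in the almost complex case are of two kinds.
Those of the first kind restrict the singularities.
If the number of branch points, counted with multiplicity, is less than $c(u)$, the linearized equation is still unobstructed, by Ivashkovich and Shevchishin \cite{IS}.
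See also \cite{Si,W}, and \cite{JY} for recent criteria in higher rank.
Beyond this bound it can really be obstructed (Example \ref{ex}).
Those of the second kind allow us to choose $J$.
McDuff \cite{M} approximates $u$ by immersed curves for nearby structures.
Shevchishin \cite[Theorem 2]{Sh} proved that curves with $c(u)\geq1$ cannot disappear along a \emph{generic} path of structures, by computing the second variation of the equation at cusps.
This is the result closest to ours.
Such generic paths are also used in work on symplectic isotopy \cite{ST,SI}.
As far as we know, both problems have remained open for arbitrary $J$ and arbitrary singularities.
In this paper, we solve them.\\

Let us describe the argument.
An infinitesimal deformation of $u$ is a section $\xi$ of $u^*TX$.
We replace it by the section $du\wedge\xi$ of the line bundle
\[
L_u=K_\Sigma\otimes\Lambda^2_{\C}u^*TX .
\]
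This is the normal bundle twisted by the ramification divisor.
In the algebraic case, its sections correspond to the adjoint curves used by Zariski.
Its degree is $c(u)+2g-2$ whatever the branch points are, where $g$ is the genus.
We will see that $L_u$ carries a real linear Cauchy--Riemann operator $P_u$.
The coefficients of $P_u$ may be discontinuous at the branch points, but they are bounded, and the kernel of $P_u$ behaves continuously when branch points appear or disappear.

Consequently, we can impose as many constraints as the expected dimension in such a way that, for all curves near $u$, an infinitesimal deformation preserving the constraints does not move the image.
Sard's theorem then shows that the constrained curves form a totally disconnected set.
Since non-immersed curves have codimension two in a large enough family of structures, all the solutions count with the same sign.
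Thus, the local degree of the problem is positive.
We never need to compute the obstruction map, which can be highly degenerate.
The result is the following (see Theorem \ref{thm:main} for a more precise form).

\begin{thm}\label{thm:A}
Let $(X,J)$ be an almost complex four-manifold and let $u$ be a simple $J$-holomorphic curve of genus $g$ with $c=c(u)\geq1$.
Then every $J'$ sufficiently close to $J$ admits a holomorphic curve of genus $g$ close to $u$.
Given $k\leq c-1$ distinct points $z_i\in\Sigma$, this curve can be required to pass through any points sufficiently close to $u(z_1),\dots,u(z_k)$.
Moreover, a neighborhood of $u$ in the moduli space of $J$-holomorphic curves has a continuous, open and finite-to-one map to $\R^{2(c+g-1)}$.
\end{thm}

The last assertion replaces dimension theory, and gives the answer to Problem \ref{pr:2}.

\begin{thm}\label{thm:B}
Let $u$ be a simple $J$-holomorphic curve.
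If $c(u)\geq2$, then $u$ is a $C^\infty$ limit of immersed $J$-holomorphic curves of the same genus.
These can be taken with pairwise transverse branches if $c(u)\geq3$, and nodal if $c(u)\geq4$.
\end{thm}

In particular, Zariski's theorem that nodal curves are dense among irreducible plane curves of given degree and genus holds for every tame almost complex structure on $\C\PP^2$.

A rational curve with $c(u)-1$ point constraints is isolated.
Under a general perturbation, it splits into a definite number $m(u)$ of immersed curves.
To describe this number, let $\Gamma_q$ be a complex plane branch which models $u$ at a branch point $q$ in the sense of \cite{MW}.
Let $e(\Gamma_q)$ be the multiplicity of the $\delta$-constant stratum in the base of its semiuniversal deformation.

\begin{thm}\label{thm:C}
Let $u$ be a simple rational $J$-holomorphic curve with $c(u)\geq1$, constrained at $c(u)-1$ distinct points of $\Sigma$ which are not branch points.
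Then
\[
m(u)=\prod_q e(\Gamma_q),
\]
where $q$ runs over the branch points of $u$.
\end{thm}

By Fantechi, G\"ottsche and van Straten \cite{FGS}, this product is the Euler number of the compactified Jacobian of a rational curve with these singularities.
For the branch $y^a=x^b$ with $a,b$ coprime, the factor is $\frac1{a+b}\binom{a+b}{a}$ \cite{Be}.
So Theorem \ref{thm:C} extends their multiplicity formula to non-integrable structures.
We prove it by showing that $m$ is upper semicontinuous for the $C^0$ topology on $J$, and that $u$ and a holomorphic model approximate \emph{each other} in this topology.

Finally, we note that the bounds $c(u)\geq1$ and $c(u)\geq2$ are optimal.
An embedded sphere with $c(u)\leq0$ has negative index and disappears for generic $J'$.
A cuspidal cubic in the plane blown up at eight of its smooth points has $c(u)=1$.
It is isolated in its moduli space, so it is not a limit of immersed rational curves.

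\subsection{Notation}
Manifolds and almost complex structures are smooth, and $X$ need not be compact.
Unless otherwise stated, closeness refers to the $C^\infty$ topology on compact sets.
The surface $\Sigma$ is closed, connected and of genus $g$.
A \emph{$J$-curve} is a non-constant holomorphic map $v\colon(\Sigma,j)\to(X,J)$, considered up to reparameterization.
The complex structure $j$ is allowed to vary.
A \emph{marked} curve carries in addition $k$ distinct ordered points of $\Sigma$.

A curve is \emph{simple} if it does not factor through a branched covering of degree larger than one, and \emph{nodal} if it is an immersion whose only multiple points are transverse double points.
A simple curve has finitely many branch points and finitely many pairs of distinct points with the same image.
Two simple $J$-curves whose images share a disc coincide.
For these facts, see \cite[Chapter 2 and Appendix E]{MS}.

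\section{The adjoint operator}

\subsection{Cauchy--Riemann operators with bounded coefficients}
We first recall the argument of \cite{HLS} in the form we need.
Let $L$ be a holomorphic line bundle of degree $c+2g-2$ on $\Sigma$.
Let $P=\bar\partial+\beta$, where $\beta\colon L\to\overline K_\Sigma\otimes L$ is antilinear, measurable and bounded.
As a map from $W^{1,4}$ to $L^4$, it is Fredholm of real index $2(c+g-1)$.

\begin{lem}\label{lem:HLS}
A nonzero element of $\ker P$ has finitely many zeros.
If $0\leq k\leq c-1$, the elements of $\ker P$ vanishing at distinct points $z_1,\dots,z_k$ form a space of real dimension $2(c-k+g-1)$.
In particular, the evaluation $\ker P\to\bigoplus_iL_{z_i}$ is surjective.
\end{lem}
\begin{proof}
By the similarity principle, a solution is locally of the form $e^wf$ with $w\in W^{1,4}$ and $f$ holomorphic.
So the zeros of a nonzero solution are isolated and count positively.
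The formal adjoint of $P$ is an operator of the same type on $K_\Sigma\otimes L^{-1}$, which has degree $-c$.
Hence $P$ is surjective if $c\geq1$, and the case $k=0$ follows.

In general, let $s$ be the canonical section of $\mathcal O(\sum z_i)$.
By the local form of solutions, division by $s$ identifies the space in question with the kernel of $\bar\partial+s^{-1}\beta s$ on $L(-\sum z_i)$.
This operator again has a bounded coefficient, so the case $k=0$ applies.
\end{proof}

\subsection{The operator $P_v$}
Let $v$ be a $J$-curve, and let $D_v$ be the linearization of the equation with respect to the map.
An infinitesimal deformation $(\xi,\dot j)$ of $(v,j)$, with $J$ fixed, satisfies
\begin{equation}\label{eq:lin}
D_v\xi+\tfrac12J\circ dv\circ\dot j=0.
\end{equation}

\begin{prop}\label{prop:P}
The line bundle $L_v=K_\Sigma\otimes\Lambda^2_{\C}v^*TX$ carries an operator $P_v$ of the above type such that
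\[
P_v(dv\wedge\xi)=dv\wedge D_v\xi
\]
for every local section $\xi$ of $v^*TX$.
In particular, for a solution of \eqref{eq:lin}, the section $\sigma=dv\wedge\xi$ belongs to $\ker P_v$ and vanishes at all branch points.
\end{prop}
\begin{proof}
In a holomorphic coordinate $z$ and a complex trivialization of $v^*TX$, we have
\[
D_v\xi=(\partial_{\bar z}\xi+A\xi+B\bar\xi)\,d\bar z
\]
with smooth matrices $A$ and $B$.
Let $v'$ be the derivative of $v$ with respect to $\operatorname{Re}z$.
Translations of $z$ preserve the equation, so both $v'$ and $iv'$ are annihilated by $D_v$.
Therefore, as observed in \cite{IS},
\begin{equation}\label{eq:v'}
\partial_{\bar z}v'+Av'=0,\qquad B\overline{v'}=0.
\end{equation}
Where $v'\neq0$, put $\tau=v'/|v'|$, and let $\tau^\perp$ be the unit vector orthogonal to $\C\tau$ with $\det(\tau,\tau^\perp)=1$.
The form $\xi\mapsto\det(v',B\bar\xi)$ is antilinear and vanishes on $v'$.
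Hence
\begin{equation}\label{eq:beta}
\det(v',B\bar\xi)=\beta\,\overline{\det(v',\xi)},\qquad \beta=\det(\tau,B\overline{\tau^\perp}).
\end{equation}
Note that $|\beta|\leq\|B\|$.
For $\sigma=\det(v',\xi)$, Eqs.\ \eqref{eq:v'} and \eqref{eq:beta} give
\[
\det(v',\partial_{\bar z}\xi+A\xi+B\bar\xi)=\partial_{\bar z}\sigma+(\operatorname{tr}A)\sigma+\beta\bar\sigma .
\]
We define $P_v$ by the right hand side.
Away from the branch points, every local section of $L_v$ has the form $dv\wedge\xi$, so these local definitions agree.
The complex linear part of $P_v$ has smooth coefficients and defines a holomorphic structure on $L_v$.
Finally, \eqref{eq:lin} implies that $D_v\xi$ takes values in the image of $dv$, so that $dv\wedge D_v\xi=0$.
\end{proof}

The next lemma does not require the curves to have the same number of branch points.
This is the reason for using $L_v$ in place of the normal bundle.

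\begin{lem}\label{lem:cont}
Let $v_\alpha$ be $J_\alpha$-curves with $(J_\alpha,j_\alpha,v_\alpha)\to(J,j,u)$, where $u$ is non-constant.
Let $\sigma_\alpha\in\ker P_{v_\alpha}$ satisfy $\sup|\sigma_\alpha|=1$.
Then a subsequence converges uniformly to a nonzero element of $\ker P_u$.
\end{lem}
\begin{proof}
Choose finitely many local coordinates and trivializations which converge with $\alpha$.
Then $A_\alpha\to A$ and $B_\alpha\to B$.
By \eqref{eq:beta}, the functions $\beta_\alpha$ are uniformly bounded, and converge to $\beta$ outside the branch points of $u$.
So $\partial_{\bar z}\sigma_\alpha$ is uniformly bounded, and $\sigma_\alpha$ is bounded in $W^{1,4}$.
A subsequence converges weakly in $W^{1,4}$ and uniformly.
By dominated convergence, the limit solves $P_u\sigma=0$.
\end{proof}

\begin{example}\label{ex}
Let $u$ be the normalization of Zariski's plane curve $F^2+G^3=0$, where $F$ and $G$ are general forms of degrees $3s$ and $2s$.
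Its ramification divisor $R$ consists of the $6s^2$ cusps.
The forms $F$ and $G$ cut out $3R$ and $2R$, so $\mathcal O(R)\cong u^*\mathcal O(s)$.
The obstruction space of \eqref{eq:lin} is $H^1(L_u(-R))$, which is dual to $H^0(u^*\mathcal O(s-3))$.
It is nonzero for all $s\geq3$, although $c(u)=18s$.
\end{example}

\section{Deformation of singular curves with constraints}
From now on, $u$ is a simple $J$-curve with $c=c(u)\geq1$.
We mark distinct points $z_1,\dots,z_k$ on it, where $0\leq k\leq c-1$.
They may be branch points.
Put $n=2(c-k+g-1)$.

\subsection{Height functions}
Choose a smooth point of the image of $u$, and coordinates $(x,y)\in\R^2\times\R^2$ around it in which the image is $\{y=0\}$.
For every map $v$ close to $u$, the corresponding part of the image is a graph $y=\gamma_v(x)$ over a fixed disc.

\begin{defn}
A \emph{height function} is a function $h(v)=\lambda(\gamma_v(x))$, where $x$ is a fixed point of the disc and $\lambda$ is a fixed linear form on $\R^2$.
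\end{defn}

Let $v$ be a curve and let $w\in\Sigma$ be the point with $v(w)=(x,\gamma_v(x))$.
The derivative of $h$ along $\xi$ is $\lambda(\xi^y(w)-d\gamma_v\,\xi^x(w))$.
It depends only on the class of $\xi(w)$ modulo the tangent plane, and hence only on the value of $\sigma=dv\wedge\xi$ at $w$.
We write it as $\hat h_v(\sigma)$.
As $\lambda$ varies, we obtain all real linear forms on the fiber of $L_v$ at $w$.

\begin{lem}\label{lem:height}
There are height functions $h_1,\dots,h_n$ with the following property.
Let $J'$ be close to $J$, and let $(v,z'_1,\dots,z'_k)$ be a marked $J'$-curve close to $u$.
If $\sigma\in\ker P_v$ vanishes at all the $z_i'$ and is annihilated by $\hat h_{1,v},\dots,\hat h_{n,v}$, then $\sigma=0$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:HLS}, the elements of $\ker P_u$ vanishing at the $z_i$ form a space of dimension $n$, and no nonzero one vanishes on a disc.
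So the forms $\hat h_u$ span the dual of this space, and we choose a basis among them.
The assertion then holds for $u$.
If it failed for a sequence converging to $u$, Lemma \ref{lem:cont} would show that it fails for $u$.
\end{proof}

For a marked map $v$ close to $u$, we define
\[
\ell(v)=\bigl(v(z_1'),\dots,v(z_k'),h_1(v),\dots,h_n(v)\bigr)\in X^k\times\R^n .
\]
Using charts of $X$, we regard its target as $\R^{4k+n}$.
Note that $4k+n$ is the expected dimension of the moduli space of marked curves.

\subsection{Main theorem}
Let $\mathcal U$ be a neighborhood of $u$ in the space of marked maps modulo reparameterization.
We write $\mathcal S(J',t)$ for the set of marked $J'$-curves $v\in\mathcal U$ with $\ell(v)=t$.
We call the pair $(J',t)$ \emph{unramified} if all elements of $\mathcal S(J',t)$ are immersions.

\begin{thm}\label{thm:main}
There is an integer $m\geq1$ such that, for every sufficiently small $\mathcal U$, the following holds on a neighborhood of $(J,\ell(u))$.
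\begin{enumerate}
\item $\mathcal S(J,\ell(u))=\{u\}$.
\item $1\leq\#\mathcal S(J',t)\leq m$ for every pair $(J',t)$.
\item The unramified pairs are open and dense, and satisfy $\#\mathcal S(J',t)=m$.
\item If $c\geq2$ and no $z_i$ is a branch point, then $(J,t)$ is unramified for almost every $t$.
\end{enumerate}
\end{thm}

Theorem \ref{thm:A} follows from (2).
For its last assertion, take $k=0$.
The only property of $\ell$ used in the proof is that of Lemma \ref{lem:height}.
So the theorem applies, with the same $\ell$, to every $J$-curve near $u$, and $\ell$ is open and finite-to-one there.

\section{Proof of the main theorem}

\subsection{Two lemmas on smooth maps}
\begin{lem}\label{lem:Sard}
Let $F\colon M\to\R^r$ and $G\colon M\to\R^s$ be smooth maps on a finite dimensional manifold, and let $a\in\R^r$.
Let $T$ be the set of points of $F^{-1}(a)$ at which $dG|_{\ker dF}$ is not surjective.
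Then $G(T)$ has measure zero.
\end{lem}
\begin{proof}
For $I\subset\{1,\dots,r\}$, let $M_I$ be the set of points where $F_i=a_i$ for $i\in I$ and the $dF_i$, $i\in I$, are independent.
It is a submanifold.
Each $p\in F^{-1}(a)$ lies on some $M_I$ with $T_pM_I=\ker dF$.
So $G(T)$ consists of critical values of the finitely many maps $G|_{M_I}$, and Sard's theorem applies.
\end{proof}

The following is a version of a theorem of Titus and Young \cite{TY}.

\begin{lem}\label{lem:degree}
Let $M\subset\R^N$ be an open ball, and let $\pi\colon M\to\R^N$ be a smooth map with totally disconnected fibers.
Assume $\pi$ is a local diffeomorphism outside a closed set $Z$, which is the image of a smooth map from a manifold of dimension $N-2$.
Then, for one of the orientations of $M$, every point is isolated in its fiber and has positive local degree.
\end{lem}
\begin{proof}
By transversality, $M\setminus Z$ is dense and path connected.
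So we can orient $M$ so that the Jacobian of $\pi$ is positive on it.
Note that $\pi(Z)$ has measure zero.

Let $\Phi=\pi^{-1}(a)$ be a fiber, and let $K$ be a non-empty, compact and relatively open subset of $\Phi$.
Take an open set $U\Subset M$ with $U\cap\Phi=\overline U\cap\Phi=K$.
There are points of $U\setminus Z$ arbitrarily close to $K$, and $\pi$ is open at these points.
So there is $a'\in\pi(U)\setminus\pi(Z)$ arbitrarily close to $a$, and
\[
\deg(\pi,U,a)=\deg(\pi,U,a')=\#(\pi^{-1}(a')\cap U)\geq1.
\]

Since $\Phi$ is locally compact and totally disconnected, each of its points lies in such a set $K$.
If $K$ were infinite, we could divide it into arbitrarily many disjoint sets of the same kind, each contributing at least one to $\deg(\pi,U,a)$.
Thus $K$ is finite, and the claim follows by taking $K$ to be a point.
\end{proof}

\subsection{A finite dimensional model}
Given compactly supported endomorphisms $S_1,\dots,S_r$ of $TX$, we put $S_b=\sum b_iS_i$ and
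\[
J'_b=e^{S_b}J'e^{-S_b},\qquad b\in\R^r .
\]
The next lemma is standard transversality.
For more precise statements about the locus of curves with cusps, see \cite{Sh}.

\begin{lem}\label{lem:model}
There are $S_1,\dots,S_r$ and an open ball $M$ about the origin of $\R^N$, $N=r+4k+n$, such that the following holds for all $J'$ close to $J$.
\begin{enumerate}
\item The pairs $(b,v)$ near $(0,u)$, where $v$ is a marked $J'_b$-curve, form a smooth manifold which is cut out transversally.
It has a chart with domain $M$, which depends continuously on $J'$ and covers all such pairs in a fixed neighborhood of $(0,u)$.
For $J'=J$, the origin corresponds to $(0,u)$.
\item The set $Z_{J'}\subset M$ of non-immersed curves is closed, and is the image of a smooth map from a manifold of dimension $N-2$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Sigma^*$ be the set of points where $u$ is an immersion and which share their image with no other point.
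Its complement is finite.
A variation $\dot J=[S,J]$ adds the term $\frac12\dot J\circ du\circ j$ to \eqref{eq:lin}.
Every smooth $u^*TX$-valued $(0,1)$-form with compact support in $\Sigma^*$ arises in this way.
By unique continuation for the adjoint of $D_u$, such forms span the cokernel of $D_u$.
So finitely many $S_i$ make the linearization surjective.
A simple curve has no automorphisms, and (1) follows from the implicit function theorem with $J'$ as a parameter.
See \cite[Chapter 3]{MS}, and \cite{W} for the variation of $j$.

Let $q$ be a branch point of $u$.
There are local solutions of $D_u\xi=0$ with $\xi(q)=0$ and with $\partial_z\xi(q)$ arbitrary.
Indeed, on the unit disc, the map
\[
C^{1,1/2}\to C^{0,1/2}\times\C^2\times\C^2,\qquad\xi\mapsto(\partial_{\bar z}\xi,\xi(0),\partial_z\xi(0))
\]
is surjective, and rescaling a small disc around $q$ makes $A$ and $B$ arbitrarily small.
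Cut off such a solution in an annulus contained in $\Sigma^*$.
The error is compensated by some $\dot J$.
We add finitely many $S_i$ of this kind for each $q$.
Then $(b,v,z)\mapsto dv(z)$, which is a section of a real rank four bundle on the universal curve, is transverse to the zero section at the points $(0,u,q)$.
After shrinking $M$, it is transverse everywhere for all $J'$ close to $J$.
Its zero set has dimension $N+2-4$, and projects onto $Z_{J'}$.
The set $Z_{J'}$ is closed because $\Sigma$ is compact.
\end{proof}

We shrink $M$ and the range of $J'$ so that all these curves are simple and Lemma \ref{lem:height} applies to them.
Define
\[
\pi_{J'}\colon M\to\R^r\times\R^{4k+n},\qquad (b,v)\mapsto(b,\ell(v)).
\]

\begin{prop}\label{prop:light}
The map $\pi_{J'}$ is a local diffeomorphism outside $Z_{J'}$, and its fibers are totally disconnected.
\end{prop}
\begin{proof}
Take a vector in $\ker d\pi_{J'}$ at any point $(b,v)$.
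Since $\dot b=0$, it is represented by a solution $(\xi,\dot j)$ of \eqref{eq:lin} for the structure $J'_b$, together with motions $\dot z_i$ of the marked points.
By Proposition \ref{prop:P}, the section $\sigma=dv\wedge\xi$ lies in $\ker P_v$.
We have $\xi(z'_i)+dv(\dot z_i)=0$, so $\sigma(z_i')=0$.
Also, $\sigma$ is annihilated by $\hat h_{1,v},\dots,\hat h_{n,v}$.
Therefore, $\sigma=0$ by Lemma \ref{lem:height}.

If $v$ is an immersion, this means that $\xi=dv(\eta)$ for a smooth vector field $\eta$.
Subtracting the infinitesimal reparameterization by $\eta$, we may assume $\xi=0$.
Then $dv\circ\dot j=0$ and $dv(\dot z_i)=0$, so the vector is zero.
This proves the first claim.

At an arbitrary point, $\sigma=0$ implies that $dh$ vanishes on $\ker d\pi_{J'}$ for \emph{every} height function $h$.
By Lemma \ref{lem:Sard}, $h$ maps each fiber of $\pi_{J'}$ to a null set of $\R$.
So $h$ is constant on any connected subset $K$ of a fiber.
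It follows that the curves in $K$ have the same graph $\gamma_v$.
They are simple and holomorphic for the same structure, so they coincide as unmarked curves.
The images of the marked points are also fixed, which leaves finitely many choices for them.
Thus $K$ is finite, and has at most one point.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Lemma \ref{lem:model} and Proposition \ref{prop:light}, Lemma \ref{lem:degree} applies to each $\pi_{J'}$.
Take a ball $U\Subset M$ about the origin whose closure meets $\pi_J^{-1}(0,\ell(u))$ only at the origin.
Let $m\geq1$ be the local degree of $\pi_J$ there.

Let $\mathcal U$ be so small that, for $J'$ close to $J$ and $b$ small, every $J'_b$-curve in $\mathcal U$ corresponds to a point of $U$.
As $(J',b,t)$ tends to $(J,0,\ell(u))$, the points of $\pi_{J'}^{-1}(b,t)\cap\overline U$ tend to the origin, so the corresponding curves lie in $\mathcal U$.
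Hence, for $(J',b,t)$ close enough,
\[
\mathcal S(J'_b,t)=\pi_{J'}^{-1}(b,t)\cap\overline U,\qquad \deg(\pi_{J'},U,(b,t))=m.
\]
This gives (1).
By Lemma \ref{lem:degree}, the local degrees at the points of this fiber are nonzero and have the same sign.
Their sum is $m$, which proves (2).

At an immersed curve the local degree is one, so an unramified pair has exactly $m$ solutions.
The unramified pairs are open, since $\overline U$ is compact and a limit of non-immersed curves is not immersed.
They are dense, since $(J'_b,t)$ is unramified whenever $(b,t)$ lies outside the null set $\pi_{J'}(Z_{J'})$.
This proves (3).

For (4), let $(0,v)\in Z_J$, and let $q$ be a branch point of $v$.
We may assume that $v$ is an immersion at its marked points.
Consider the linear map $\ker db\to\ker P_v$ which sends a tangent vector to $\sigma=dv\wedge\xi$.
Its image consists of sections vanishing at $q$.
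As $c\geq2$, its rank is at most $2(c+g-2)$ by Lemma \ref{lem:HLS}.
On its kernel, the height functions have zero derivative, and the derivative of $v(z'_i)$ lies in the tangent plane of $v$.
So the rank of $d\ell$ on $\ker db$ is at most
\[
2(c+g-2)+2k=4k+n-2.
\]
By Lemma \ref{lem:Sard}, applied to $F=b$ and $G=\ell$, the values of $\ell$ on non-immersed $J$-curves form a null set.
\qed

\section{Applications of the main theorem}

\subsection{Approximation by nodal curves}
\begin{proof}[Proof of Theorem \ref{thm:B}]
Take $k=0$.
If $c\geq2$, then (2) and (4) of Theorem \ref{thm:main} give immersed $J$-curves in every neighborhood of $u$.
So we may assume that $u$ is an immersion.
Then $P_u$ is the usual normal operator, and it is surjective.
Thus, the $J$-curves near $u$ form a manifold $\mathcal M$ whose tangent space at $v$ is $\ker P_v$.

By Lemma \ref{lem:HLS}, for $s\leq c-1$ the map
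\[
(v,w_1,\dots,w_s)\mapsto(v(w_1),\dots,v(w_s))\in X^s
\]
is a submersion on the space of curves with $s$ distinct points.
By parametric transversality, for almost every $v\in\mathcal M$, its restriction to the configurations on $v$ is transverse to the small diagonal of $X^s$.
For $s=2$, this says that any two branches of $v$ are transverse.
For $s=3$, the diagonal has codimension eight and the configurations have dimension six, so $v$ has no triple point.
\end{proof}

\subsection{Multiplicities of rational curves}
In the rest of the paper, $\Sigma=\PP^1$ with its standard complex structure, and $k=c-1$.
Then $n=0$, and $\ell$ is the evaluation at the marked points.
By Theorem \ref{thm:main} (3), the integer $m$ depends only on the marked curve and on $J$ near its image.
We write it as $m(u)$.

\begin{lem}\label{lem:semi}
Let $J_\alpha\to J$ uniformly on a neighborhood of $u(\Sigma)$.
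Let $u_\alpha\colon\PP^1\to X$ be $J_\alpha$-holomorphic maps converging uniformly to $u$, with the same marked points.
Then, for large $\alpha$, the curve $u_\alpha$ is simple and $m(u_\alpha)\leq m(u)$.
\end{lem}
\begin{proof}
Take a small closed disc which meets $u(\Sigma)$ transversally in one smooth point.
Its intersection number with any map $C^0$ close to $u$ is $\pm1$.
So such a map is not a multiple cover.

Cover $\Sigma$ by small discs which $u$ maps into charts where $J$ is nearly constant.
If $J'$ is $C^0$ close to $J$ and $v$ is a $J'$-holomorphic map $C^0$ close to $u$, then on these discs $\bar\partial v+Q(v)\partial v=0$ with $\sup|Q|$ small.
The Calder\'on--Zygmund inequality gives a uniform bound for $v$ in $W^{1,4}$.
Hence, if the structures converge uniformly, a sequence of such maps has a subsequence converging uniformly to a holomorphic map for the limit structure.
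If the structures converge smoothly, so does the subsequence.

Let $\mathcal S_\epsilon(J',t)$ be the set of marked $J'$-curves with $\ell=t$ which have a representative within $C^0$ distance $\epsilon$ of $u$, marked points included.
By Theorem \ref{thm:main} (1) and the above compactness, we can fix a small $\epsilon$ with $\mathcal S_\epsilon(J,\ell(u))=\{u\}$.
By compactness again, $\mathcal S_\epsilon=\mathcal S_{\epsilon/2}$ on a $C^0$ neighborhood $\mathcal V$ of $(J,\ell(u))$ in the space of smooth data.
We take $\mathcal V$ to be connected by smooth paths.

For $(J',t)\in\mathcal V$, the set $\mathcal S_\epsilon(J',t)$ is compact, and it is discrete by Theorem \ref{thm:main} (1).
Let $\mu(J',t)$ be the sum of $m(v)$ over this finite set.
For a pair $C^\infty$ close to $(J',t)$, the set $\mathcal S_\epsilon$ consists exactly of the solutions near the points of $\mathcal S_\epsilon(J',t)$.
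By Theorem \ref{thm:main} (3), it has $\mu(J',t)$ elements for an open dense set of such pairs.
Therefore, $\mu$ is locally constant in the $C^\infty$ topology.
So $\mu=m(u)$ on $\mathcal V$, and $m(u_\alpha)$ is one of the positive terms of such a sum.
\end{proof}

We now state the theorem of Micallef and White \cite[Section 6]{MW}; see also \cite[Theorem E.1.1]{MS}.
Let $q$ be a branch point of $u$, and let $z$ be a holomorphic coordinate centered at $q$.
There are a $C^1$ chart $\Psi_q$ of $X$ with values in $\C^2$, whose differential at $u(q)$ is complex linear, a local $C^1$ diffeomorphism $\psi_q$ of $(\C,0)$, and a holomorphic germ $f_q$, such that
\[
\Psi_q\circ u=f_q\circ\psi_q,\qquad f_q(z)=(z^{a_q},\rho_q(z)),\qquad \rho_q(z)=O(z^{a_q+1}).
\]
Comparing leading terms shows that $d\psi_q(0)$ is complex linear.
So, after rescaling $z$, we have $\psi_q(z)=z+o(z)$.
The germ $f_q$ is injective because $u$ is simple.
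Its image is the branch $\Gamma_q$ of Theorem \ref{thm:C}.
The argument below applies to any choice of these data.

\begin{lem}\label{lem:Y}
There are a smooth complex surface $Y$ and an injective holomorphic map $\nu\colon\Sigma\to Y$ with $c(\nu)=c$, which has the same branch points as $u$ and is given by $f_q$ near each $q$.
If no marked point is a branch point, they can be chosen so that $m(\nu)=\prod_qe(\Gamma_q)$.
\end{lem}
\begin{proof}
Take a holomorphic line bundle of degree $c-2-\sum(a_q-1)$ on $\Sigma$, trivialized over small disjoint discs $\{|z|<r\}$ around the points $q$.
Take a thin disc bundle in it which is $\{|w|<r'\}$ over these discs.
For small $r'$, the open map
\[
T_q(z,w)=(z^{a_q},\rho_q(z)+w)
\]
is an embedding on $\{r/2<|z|<r,\ |w|<r'\}$.
We obtain $Y$ by replacing the part of the disc bundle over $\{|z|<r\}$ by its image under $T_q$, glued along this collar.
The zero section gives $\nu$.
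The Jacobian of $T_q$ vanishes to order $a_q-1$, so $c(\nu)=c$.

Assume first $c\geq2$.
Let $C=\nu(\Sigma)$, with normal sheaf $\mathcal N=\mathcal O_C(C)$, conductor ideal $\mathcal A$ and arithmetic genus $\delta$.
Let $t=\ell(\nu)$, which we regard as a divisor of degree $c-1$ on the smooth part of $C$.
By adjunction, $\mathcal A\mathcal N=\nu_*L_\nu$, so $\mathcal A\mathcal N(-t)=\nu_*\mathcal O(-1)$ has no cohomology.
Therefore,
\begin{equation}\label{eq:cond}
H^1(\mathcal N(-t))=0,\qquad H^0(\mathcal N(-t))\xrightarrow{\ \sim\ }H^0(\mathcal N/\mathcal A\mathcal N)\cong\C^\delta .
\end{equation}
It follows that the Douady space $\mathcal D$ of $Y$ is smooth at $C$, and that the curves through $t'$ form a family of $\delta$-dimensional submanifolds $\mathcal D_{t'}$, for $t'$ near $t$.

Let $\Lambda$ be the product of the bases of the semiuniversal deformations of the $\Gamma_q$.
Let $\kappa\colon\mathcal D\to\Lambda$ be a classifying map, and let $\Delta\subset\Lambda$ be the product of the $\delta$-constant strata.
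We use the following facts about the $\delta$-constant stratum of a reduced plane curve singularity \cite{DH}, \cite[Section II.2.7]{GLS}.
It has pure codimension $\delta$, its tangent cone is supported on the linear subspace given by the conductor, and it is smooth if all the branches are smooth.

By \eqref{eq:cond}, $\kappa$ embeds $\mathcal D_t$ as a submanifold whose tangent space is complementary to the support of the tangent cone of $\Delta$.
So their intersection number is $\operatorname{mult}_0\Delta=\prod_qe(\Gamma_q)$.
This is also the number of points of $\mathcal D_{t'}\cap\kappa^{-1}(\Delta)$ near $C$, counted with multiplicity.
By the genus formula, these points are the rational curves near $C$ through $t'$.
Their normalizations are close to $\nu$ by Gromov compactness, since a stable map of genus zero with image cycle $C$ is $\nu$ itself.
By Theorem \ref{thm:main} (3) and (4), for almost every $t'$ there are $m(\nu)$ such curves, and all their branches are smooth.
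At each of them, $\Delta$ is smooth by openness of versality, and \eqref{eq:cond} applied to that curve shows that the intersection is transverse.
This proves the formula.

If $c=1$, construct the surface for $c=2$, and let $Y$ be its blow-up at a smooth point $t$ of the curve.
The blow-ups at nearby points $t'$ give complex structures converging to that of $Y$.
Their rational curves near $\nu$ are the strict transforms of the curves through $t'$ counted above.
So the same formula holds.
\end{proof}

The normal form of \cite{MW} was used in \cite{Sh,ST} to compare pseudoholomorphic curves with holomorphic ones near their singular points.
We need such a comparison along the whole curve.

\begin{lem}\label{lem:approx}
Let $C=\nu(\Sigma)$.
For small $\epsilon>0$, there are a $C^1$ diffeomorphism $\varphi_\epsilon$ of $\Sigma$ and a local $C^1$ diffeomorphism $H_\epsilon$ from a neighborhood of $C$ to $X$, such that
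\[
H_\epsilon\circ\nu\circ\varphi_\epsilon=u.
\]
As $\epsilon\to0$, we have $\varphi_\epsilon\to\mathrm{id}$, and $dH_\epsilon|_C$ converges uniformly to a complex linear isomorphism $E_0\colon\nu^*TY\to u^*TX$.
\end{lem}
\begin{proof}
By \eqref{eq:v'}, near $q$ the derivative of $u$ is $z^{a_q-1}$ times a nowhere vanishing smooth section, and the same holds for $\nu$.
So the images of $d\nu$ and $du$ extend to line subbundles, and $du\circ d\nu^{-1}$ extends to an isomorphism between them.
At $q$, it is the restriction of $d\Psi_q^{-1}(0)$.
The quotient line bundles have the same degree, since $c(\nu)=c(u)$.
Hence there is a continuous complex linear isomorphism $E_0$ with
\[
E_0\circ d\nu=du,\qquad E_0(q)=d\Psi_q^{-1}(0).
\]

Let $\chi$ be a smooth function which is $1$ for $|z|\leq1$ and $0$ for $|z|\geq2$.
Near each $q$, put
\[
\varphi_\epsilon(z)=z+\chi(z/\epsilon)(\psi_q(z)-z),
\]
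and let $\varphi_\epsilon$ be the identity elsewhere.
Then $\varphi_\epsilon\to\mathrm{id}$ in $C^1$.
The map $\tilde u=u\circ\varphi_\epsilon^{-1}$ equals $\Psi_q^{-1}\circ f_q$ for $|z|\leq\epsilon/2$, and equals $u$ for $|z|\geq2\epsilon$.
In a smooth chart of $X$, we have $d\tilde u-du=o(1)|z|^{a_q-1}$, where $o(1)$ refers to $\epsilon\to0$.

In the same chart, put
\[
E_1=\chi(4z/\epsilon)\,d\Psi_q^{-1}(f_q(z))+(1-\chi(4z/\epsilon))E_0,
\]
and let $E_1=E_0$ elsewhere.
Then $E_1=E_0+o(1)$, so $E_1\circ d\nu-d\tilde u=o(1)|z|^{a_q-1}$.
This difference vanishes for $|z|\leq\epsilon/4$ and for $|z|\geq2\epsilon$.
Change $E_1$ on the tangent planes of $C$, leaving it unchanged on their orthogonal complements, so that the result $E$ satisfies $E\circ d\nu=d\tilde u$.
Since $|d\nu|$ is comparable to $|z|^{a_q-1}$, we still have $E=E_0+o(1)$.

Embed $X$ in a Euclidean space.
On the compact smooth surface obtained from $C$ by removing the discs $\{|z|<\epsilon/8\}$, the map $\tilde u\circ\nu^{-1}$ is $C^1$, and $E$ is a continuous extension of its differential.
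By Whitney's extension theorem, they form the $1$-jet of a $C^1$ map on a neighborhood.
Along $C$, this jet agrees with that of $\Psi_q^{-1}$ for $\epsilon/8\leq|z|\leq\epsilon/4$.
Patch the maps there by a partition of unity, and retract onto $X$.
The resulting map $H_\epsilon$ satisfies $H_\epsilon\circ\nu=\tilde u$ and $dH_\epsilon|_C=E$.
In particular, it is a local diffeomorphism near $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Lemma \ref{lem:Y}, it suffices to prove $m(u)=m(\nu)$.
Let $J_Y$ be the complex structure of $Y$.
The almost complex structures near a given one are parameterized by small antilinear endomorphisms.
So a $C^0$ small perturbation, defined near a compact set, can be cut off to a $C^0$ small global perturbation.

On a small neighborhood $W$ of $C$, depending on $\epsilon$, we have $H_\epsilon^*J=J_Y+o(1)$.
Approximate $H_\epsilon$ in $C^1$ by a smooth local diffeomorphism $H$.
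Then $u=H\circ u_\epsilon$ for a map $u_\epsilon\colon\Sigma\to W$, which is as close to $\nu\circ\varphi_\epsilon$ as we wish.
It is holomorphic for the smooth structure $H^*J=J_Y+o(1)$.
For $J'$ near $J$, composition with $H$ identifies the $H^*J'$-curves near $u_\epsilon$ with the $J'$-curves near $u$.
Thus $m(u_\epsilon)=m(u)$.
Letting $\epsilon\to0$ and applying Lemma \ref{lem:semi} to $\nu$, we obtain
\[
m(u)\leq m(\nu).
\]

Two points with the same image under $u_\epsilon$ have the same image under $u$.
There are finitely many such pairs, and $\nu\circ\varphi_\epsilon$ separates them.
So we may assume $u_\epsilon$ is injective.
Fix one such choice, and replace $(X,J,u)$ by $(W,H^*J,u_\epsilon)$.
This changes neither $c$, nor $m$, nor the germs $f_q$.
Thus, we may assume that $u$ is injective.

Now apply Lemma \ref{lem:approx} again.
The new map $H_\epsilon$ is injective on $C$, so it is an embedding near $C$, and so is a close smooth approximation $H$.
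The maps $H\circ\nu$ converge uniformly to $u$ as $\epsilon\to0$.
They are holomorphic for $H_*J_Y$, which is $J+o(1)$ near $H(C)$.
Applying Lemma \ref{lem:semi} to $u$, we obtain $m(\nu)\leq m(u)$.
\end{proof}

\subsection{Rational curves in the projective plane}
Let $N_d$ be the number of rational plane curves of degree $d$ through $3d-1$ general points.
It is also the number of rational $J$-curves of degree $d$ through $3d-1$ points, for a generic choice of the tame structure $J$ and of the points \cite[Section 7.4]{MS}.
We can now remove the genericity.

\begin{cor}
Let $J$ be any almost complex structure on $\C\PP^2$ tamed by the Fubini--Study form, and let $p_1,\dots,p_{3d-1}$ be any distinct points.
Then there are finitely many simple marked rational $J$-curves $u$ of degree $d$ with $u(z_i)=p_i$, and
\[
\sum_um(u)\leq N_d .
\]
Equality holds if no simple rational $J$-curve of degree $d'<d$ contains $3d'$ of the points.
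\end{cor}
\begin{proof}
Take finitely many such curves, and disjoint neighborhoods of them as in Theorem \ref{thm:main}.
By (3) of that theorem, arbitrarily close to the given data there are generic data which are unramified for all of these neighborhoods.
The neighborhoods then contain $\sum m(u)$ of the $N_d$ solutions.
This proves the finiteness and the inequality.

If the inequality is strict, Gromov compactness gives a stable $J$-holomorphic map of genus zero and degree $d$ through the $p_i$ which is not one of our curves.
Its non-constant components cover simple rational curves of degrees $d_j$, with $\sum d_j\leq d$.
If some $d_j$ were equal to $d$, there would be no other non-constant component.
There would be no constant component either, as the $p_i$ are distinct, and the map would be one of our curves.
So all $d_j$ are less than $d$.
Under the stated assumption, the image then contains at most $\sum(3d_j-1)\leq3d-2$ of the points, a contradiction.
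\end{proof}

\end{document}
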